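\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}{Remark}
\newtheorem{Lemma}{Lemma}
\newtheorem{Example}{Example}
\newtheorem{Definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}
{\Large\bf Relative and strong difference families in large groups}
\vskip12pt
Claude. Autonomous unpublished manuscript
\vskip12pt
\end{center}

\noindent {\bf Abstract:}
For every block size $k\geq 3$, we give necessary and sufficient conditions for the existence of a $(G,N,k,\lambda)$ relative difference family, where $G$ is any finite group, $\lambda$ is arbitrary, and $|G:N|$ exceeds a bound depending only on $k$. The existence of strong difference families in all large groups is settled as well. In particular, every $(G,k,\mu)$ strong difference family, of special type or not, implies a relative difference family over $G\times M$ for every large group $M$ of order $1$ modulo $\mu$. As applications, we determine all large orders of cyclic and of $1$-rotational $(v,k,1)$ designs, and the exact maximum size of a $(v,k,1)$ optical orthogonal code for all large $v$.

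\section{Introduction}

We consider differences in finite groups, which are written multiplicatively except for $\Z_v$ and the additive group of the field $\F_q$. Multisets are listed in square brackets and identified with their multiplicity functions. Thus $D+D'$, $D-D'$ and $D\leq D'$ are meant pointwise, $|D|$ counts multiplicities, and a set is a multiset without repetitions. The sum of $\lambda$ copies of $S$ is $\underline{\lambda}S$. An integer $k\geq 3$ is fixed, and
$$m=\binom{k}{2},\qquad h=2m=k(k-1).$$

\begin{Definition}
A {\em block} in a group $G$ is a multiset $B=[b_1,\dots,b_k]$ on $G$. Its list of differences is $\Delta B=[b_ib_j^{-1}:i\neq j]$, and $\Delta\mathfrak B=\sum_{B\in\mathfrak B}\Delta B$ for a family $\mathfrak B$ of blocks, in which repetitions are allowed. If $\Delta\mathfrak B=\underline{\lambda}(G\setminus N)$ for a subgroup $N$, then $\mathfrak B$ is a $(G,N,k,\lambda)$ {\em relative difference family} $($DF$)$. If $\Delta\mathfrak B=\underline{\mu}G$, then $\mathfrak B$ is a $(G,k,\mu)$ {\em strong difference family} $($SDF$)$.
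\end{Definition}

When $1$ does not occur in $\Delta\mathfrak B$, as in a DF, the blocks are automatically $k$-subsets. A DF in $\Z_{nu}$ relative to the subgroup of order $n$ is called a {\em cyclic} $(nu,n,k,\lambda)$-DF.

\begin{Definition}\label{def:adm}
A multiset $D$ on $G$ is {\em admissible} if
\begin{itemize}
\item[{\rm (A1)}] $D(g)=D(g^{-1})$ for all $g$, and $D(g)$ is even whenever $g^2=1$;
\item[{\rm (A2)}] $|D|\equiv 0\pmod{k(k-1)}$;
\item[{\rm (A3)}] $k$ is even, or $\sum_{g\notin H}D(g)\equiv 0\pmod 4$ for every subgroup $H$ of index $2$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{prop:nec}
The list of differences of any family of blocks is admissible.
\end{Proposition}

\begin{proof}
The pairs $(i,j)$ and $(j,i)$ give mutually inverse differences, and each block has $k(k-1)$ differences. A block with $a$ entries in a subgroup $H$ of index $2$ has $2a(k-a)$ differences outside $H$, and this is a multiple of $4$ when $k$ is odd.
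\end{proof}

\begin{Example}
For $k=5$, the set $\Z_{22}\setminus\{0,11\}$ satisfies {\rm (A1)} and {\rm (A2)}. It contains ten odd residues, so it violates {\rm (A3)}.
\end{Example}

For general $k$, the known existence theorems rest on finite fields. Wilson \cite{w} obtained DFs in $\F_q$ for all large admissible $q$. Buratti \cite{b99} introduced SDFs as a tool for building DFs in $G\times\F_q$, and Buratti and Pasotti \cite{bp} showed that a $(G,k,\mu)$-SDF gives a $(G\times\F_q,G\times\{0\},k,1)$-DF for all large prime powers $q\equiv\mu+1\pmod{2\mu}$. Building on \cite{cfw}, Chang, Costa, Feng and Wang \cite[Theorems 2 and 4]{ccfw} reached all prime powers $q\equiv 1\pmod\mu$ above an explicit bound depending on $k$ and $\mu$, provided that $G$ is abelian and the SDF follows one of two patterns, of types $2$ and $4$.

Whole congruence classes of orders have been handled for small blocks. Cyclic DFs with $k=3$ were classified by Wang and Chang \cite{wc}. Cyclic $(nu,n,4,1)$-DFs with $n\in\{1,2,3,4,6\}$ were classified by Zhang, Feng and Wang \cite{zfw} and by Zhao et al.\ \cite{zz}. For arbitrary $k$ and arbitrary groups, the strongest result we know of is approximate: a recent theorem of Chee \cite{chee} implies that a group of order $v$ with $o(v)$ involutions has a family of blocks whose differences are distinct and miss only $o(v)$ elements.

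We prove an exact result for every block size and every group.

\begin{Theorem}\label{thm:DF}
There is an integer $u_0=u_0(k)$ with the following property. Let $N$ be a subgroup of a finite group $G$ with $|G:N|\geq u_0$, and let $\lambda\geq 1$. Then a $(G,N,k,\lambda)$-DF exists if and only if
\begin{itemize}
\item[$1)$] $\lambda$ is even, or $N$ contains all involutions of $G$;
\item[$2)$] $\lambda(|G|-|N|)\equiv 0\pmod{k(k-1)}$;
\item[$3)$] $k$ is even, or $\lambda\,|G\setminus(N\cup H)|\equiv 0\pmod 4$ for every subgroup $H$ of index $2$ in $G$.
\end{itemize}
\end{Theorem}

Compared with the asymptotic theorems of \cite{ccfw}, no pattern, commutativity or field is needed, and the threshold does not depend on $\mu$ (see Theorem \ref{thm:lift} and Remark \ref{rmk:compare}). Theorem \ref{thm:DF} follows from a converse of Proposition \ref{prop:nec} for nearly constant multisets.

\begin{Theorem}\label{thm:main}
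There is $\varepsilon=\varepsilon(k)>0$, and for each integer $\lambda\geq1$ there is $v_0=v_0(k,\lambda)$, such that the following holds. Let $G$ be a group of order $v\geq v_0$ and let $D$ be an admissible multiset on $G$ with
$$D(1)=0\qquad\mbox{and}\qquad\sum_{g\in G}|D(g)-\lambda|\leq\varepsilon v.$$
Then $D=\Delta\mathfrak B$ for some family $\mathfrak B$ of $k$-subsets of $G$.
\end{Theorem}

Section 2 constructs a small set of differences that can absorb any admissible part of a given reserve. Section 3 deduces Theorems \ref{thm:DF} and \ref{thm:main} and the results on SDFs. Section 4 treats group divisible designs, balanced incomplete block designs and optical orthogonal codes, and Section 5 lists some open questions.

The proof uses the absorbing method, and several of its ideas are borrowed. Absorbers for graph decompositions are due to Barber, K\"uhn, Lo and Osthus \cite{bklo}. The plan of combining a random reserve, one absorber of proportional size and an approximate decomposition follows Delcourt and Postle \cite{dp}, as does the use of short windows in a sequence in Proposition \ref{prop:abs}. Generating a lattice modulo a fixed integer is a device of Keevash \cite{kee}. M\"uyesser and Pokrovskiy \cite{mp} developed absorption in arbitrary groups, where sets with trivial product and elements with many square roots play roles like those they play here. Our contribution is the construction of absorbers for differences.

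Besides standard concentration inequalities, we quote two theorems. A graph is {\em $K_k$-divisible} if its number of edges is a multiple of $m$ and all its degrees are multiples of $k-1$. A {\em $K_k$-decomposition} is a partition of its edges into $k$-cliques. A {\em fractional} $K_k$-decomposition gives nonnegative weights to the $k$-cliques so that the cliques through each edge have total weight $1$.

\begin{Theorem}\label{thm:dense}
There are $\gamma=\gamma(k)\in(0,1)$ and $n_0=n_0(k)$ such that every graph with $n\geq n_0$ vertices and minimum degree at least $(1-\gamma)n$
\begin{itemize}
\item[$1)$] {\rm \cite{yus}} has a fractional $K_k$-decomposition;
\item[$2)$] {\rm \cite{bklo}} has a $K_k$-decomposition if it is $K_k$-divisible.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{thm:kahn}{\rm \cite{kahn}}
For every $\eta>0$ there is $\delta=\delta(m,\eta)>0$ with the following property. Suppose that the edges of an $m$-uniform hypergraph on a vertex set $V$ carry nonnegative weights with sum $w$, that the edges through any vertex have total weight at most $1$, and that the edges through any two distinct vertices have total weight at most $\delta$. Then there is a matching with at least $w-\eta|V|$ edges.
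\end{Theorem}

\section{Absorbers for differences}

From now on $G$ has order $v$. The phrase ``for large $v$'' refers to a bound that depends only on $k$ and on the numerical parameters of the statement, and never on the structure of $G$.

The {\em class} of $g\in G$ is $\bar g=\{g,g^{-1}\}$, and $\Omega$ is the set of classes. Multisets of classes are viewed as vectors in $\Z^\Omega$. For a block $B=[b_1,\dots,b_k]$ put
$$\partial B=\sum_{i<j}\overline{b_ib_j^{-1}}.$$
A multiset of classes is {\em decomposable} if it is a (possibly empty) sum of multisets $\partial B$. For $D$ satisfying (A1), define $T_D(\bar g)=|\bar g|D(g)/2$, where $|\bar g|\in\{1,2\}$ is the number of elements in the class. The map $D\mapsto T_D$ is an additive bijection onto the multisets of classes, and it sends $\Delta B$ to $\partial B$. So $D$ is a list of differences if and only if $T_D$ is decomposable.

Call $X\in\Z^\Omega$ {\em balanced} if its coordinate sum $|X|$ is a multiple of $m$ and, when $k$ is odd, its coordinates at the classes outside $H$ have even sum for every subgroup $H$ of index $2$. The subgroup $G^2$ generated by the squares is the intersection of the subgroups of index at most $2$. Hence the second requirement says that $\prod_{\bar g\in\Omega}g^{X(\bar g)}\in G^2$, whatever the order of the factors and the choice of representatives. The balanced vectors form a group, and $T_D$ is balanced exactly when $D$ is admissible. In particular, decomposable multisets are balanced.

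An element $g$, or its class, is {\em ordinary} if $g\neq1$ and $g$ has at most $\sqrt v$ square roots. This property is invariant under inversion, and at most $\sqrt v+1$ elements fail to have it.

A {\em labelling} of a graph $F$ is any map $u\mapsto x_u$ from $V(F)$ to $G$, not necessarily injective. The class of an edge $uw$ is the class of $x_ux_w^{-1}$, and $\partial F$ is the multiset of classes of all edges. Multiplying all labels on the right by the same element does not change $\partial F$. If $F$ has a $K_k$-decomposition, then $\partial F$ is decomposable.

\begin{Lemma}\label{lem:label}
Let $e\geq 1$ and let $v$ be large. Let $F$ be a graph with $e$ edges, and let $V_0$ be an independent set of $F$, labelled so that $x_ux_{u'}^{-1}$ is ordinary whenever distinct $u,u'\in V_0$ have a common neighbour. Given a set $\Phi$ of at most $v/(4e)$ classes, the labelling extends to $F$ in such a way that $\partial F$ is a set of ordinary classes disjoint from $\Phi$.
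\end{Lemma}

\begin{proof}
Label the vertices outside $V_0$ independently and uniformly at random. The difference along each edge is uniform on $G$. So the probability that some edge has a class that is in $\Phi$ or is not ordinary is at most $e(2|\Phi|+\sqrt v+1)/v\leq 1/2+o(1)$.

Consider two distinct edges. If one of them has an end that lies neither in $V_0$ nor on the other edge, then conditioning on all other labels shows that their classes agree with probability at most $2/v$. Otherwise the edges are $wu$ and $wu'$ with $u,u'\in V_0$. Their differences are $z=x_wx_u^{-1}$ and $zc$, where $c=x_ux_{u'}^{-1}$ is ordinary. Their classes agree exactly when $z^2=c^{-1}$, which has probability at most $v^{-1/2}$. The total probability of failure is therefore less than $1$.
\end{proof}

Without its last clause, the next lemma is in \cite{bklo}; see also \cite{dkp} for related constructions. The last clause is what allows us to use Lemma \ref{lem:label}.

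\begin{Lemma}\label{lem:graph}
For every $K_k$-divisible graph $F$ there is a graph $F^*$, containing $V(F)$ as an independent set, such that $F^*$ and $F\cup F^*$ both have $K_k$-decompositions, and any two vertices of $F$ with a common neighbour in $F^*$ are adjacent in $F$.
\end{Lemma}

\begin{proof}
First ignore the last clause. Take a complete $t$-partite graph whose parts all have the same size, a multiple of $h$, with one part containing $V(F)$. This graph and its union with $F$ are $K_k$-divisible, and for large $t$ Theorem \ref{thm:dense} decomposes both. Call it a weak absorber for $F$.

For each edge $e$ of $F$ take a set $Z_e$ of $k-2$ new vertices. For each $u\in e$ and $z\in Z_e$ take a further set $W_{u,z}$ of $k-2$ new vertices. The set $W_u=\bigcup_z W_{u,z}$ has $(k-2)^2\deg_F(u)$ elements, so it can be partitioned into $(k-1)$-sets. Define two families of $k$-cliques:
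\begin{itemize}
\item $\mathcal P$ consists of the cliques on $e\cup Z_e$, and on $\{u\}\cup W$ for each part $W$ of each $W_u$;
\item $\mathcal Q$ consists of the cliques on $\{u,z\}\cup W_{u,z}$.
\end{itemize}
Each family is edge-disjoint. The edges of $F$ are covered by $\mathcal P$ and not by $\mathcal Q$. Apart from these, the two families cover the same edges meeting $V(F)$. For each edge outside $F$ that is covered by $\mathcal P$ but not by $\mathcal Q$, add to $\mathcal Q$ a clique made of that edge and $k-2$ new vertices. The added cliques avoid $V(F)$.

Let $P$ and $Q$ be the unions of the resulting families. Then $P\subseteq F\cup Q$, and the edges of $F\cup Q$ not in $P$ form a $K_k$-divisible graph $F'$ on $V(Q)\setminus V(F)$. Let $F''$ be a weak absorber for $F'$ whose other vertices are new, and set $F^*=Q\cup F''$. The edge-disjoint unions
$$F^*=Q\cup F''\qquad\mbox{and}\qquad F\cup F^*=P\cup(F'\cup F'')$$
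give the two decompositions. A vertex with more than one neighbour in $V(F)$ lies in some $Z_e$, and those neighbours are the ends of $e$.
\end{proof}

\begin{Definition}
A nonempty multiset $Y$ of classes is {\em null} if $m$ divides $|Y|$ and, when $k$ is odd, one can write $Y=\bar g_1+\dots+\bar g_n$ with $g_1g_2\cdots g_n=1$.
\end{Definition}

Null multisets are balanced. The multiset $m\bar 1$ is null, and so is $h\bar g$ for every $g$, since $(gg^{-1})^m=1$. We first absorb a single null multiset of bounded size.

\begin{Proposition}\label{prop:small}
For every $s$ there is $c=c(k,s)$ such that the following holds for large $v$. Let $Y$ be a null multiset of at most $s$ ordinary classes, and let $\Phi$ be a set of at most $v/c$ classes. Then there is a set $A_Y$ of at most $c$ classes, disjoint from $\Phi$, such that $A_Y$ and $A_Y+Y$ are both decomposable.
\end{Proposition}

\begin{proof}
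Write $Y=\bar g_1+\dots+\bar g_n$, with $g_1\cdots g_n=1$ if $k$ is odd. Note that $n\geq m\geq3$.
\begin{itemize}
\item If $k$ is odd, let $d=2$ and let $F_0$ be an $n$-cycle whose $i$th vertex has label $g_ig_{i+1}\cdots g_n$.
\item If $k$ is even, let $d=1$ and let $F_0$ be a matching of $n$ edges, the $i$th having labels $g_i$ and $1$.
\end{itemize}
In both cases $F_0$ is $d$-regular, has $2n/d$ vertices, and satisfies $\partial F_0=Y$.

Take $d(k-2)/2$ disjoint copies of $K_k$, subdivide one edge in each, and identify the subdividing vertices. This gives a graph $J$ with a root of degree $d(k-2)$ and all other degrees equal to $k-1$. Let $e(J)$ be its number of edges. Form $F_1$ from $F_0$ by attaching at each vertex $u$ a new copy $J_u$ of $J$ rooted at $u$. Form $F_2$ from copies $J'_u$ of $J$, one for each $u\in V(F_0)$, by identifying all their roots.

Both graphs are $K_k$-divisible. Indeed, the vertices of $F_0$ have degree $d(k-1)$ in $F_1$. The root of $F_2$ has degree $2n(k-2)$, and $k(k-1)$ divides $2n$. The numbers of edges, $n+(2n/d)e(J)$ and $(2n/d)e(J)$, are multiples of $n$ and hence of $m$. Let $F_1^*$ and $F_2^*$ be given by Lemma \ref{lem:graph}. As unlabelled graphs, all of these depend only on $k$ and $n$.

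Label the root of $F_2$ by $1$, and use Lemma \ref{lem:label} to label $F_2$ so that $\partial F_2$ is a set of ordinary classes disjoint from $\Phi$. Label each $J_u$ by multiplying the labels of $J'_u$ on the right by the label of $u$ in $F_0$. This extends the labelling of $F_0$ to $F_1$, and
$$\partial F_1=Y+\partial F_2.$$
All edges of $F_1$ and $F_2$ now have ordinary classes. By the last clause of Lemma \ref{lem:graph}, Lemma \ref{lem:label} applies to $F_i^*$ with $V_0=V(F_i)$. Apply it for $i=1$ and then for $i=2$, each time avoiding $\Phi$ and the classes chosen before. If $c$ is large enough, all three applications are allowed, and
$$A_Y=\partial F_2+\partial F_1^*+\partial F_2^*$$
is a set of at most $c$ classes disjoint from $\Phi$. Finally,
$$A_Y=\partial F_1^*+\partial(F_2\cup F_2^*)\qquad\mbox{and}\qquad A_Y+Y=\partial(F_1\cup F_1^*)+\partial F_2^*$$
are decomposable.
\end{proof}

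Call a set $R$ of ordinary classes {\em spanning} if every $g\neq1$ is a product $st$ with $\bar s,\bar t\in R$.

\begin{Lemma}\label{lem:lattice}
Let $R$ be spanning and $U=R\cup\{\bar1\}$. The group of balanced vectors supported on $U$ is generated by the null multisets of size at most $h$ supported on $U$.
\end{Lemma}

\begin{proof}
Let $L$ be the quotient of $\Z^U$ by the subgroup these multisets generate. Then $m\bar1$ vanishes in $L$. For $\bar s\in U$ let $f(s)\in L$ be the image of $\bar s-\bar1$, so that $f(1)=0$ and $f(s^{-1})=f(s)$. A balanced $X\in\Z^U$ has image $\sum_{\bar s}X(\bar s)f(s)$, and we must show that this is zero.

If $k$ is even, then $\bar s+(m-1)\bar1$ is null, so every $f(s)$ is zero.

Let $k$ be odd. If $s_1\cdots s_j=1$ with $j\leq6$ and all $\bar s_i\in U$, then $\bar s_1+\dots+\bar s_j+(h-j)\bar1$ is null, as $h\geq6$. Hence
\begin{equation}\label{eq:rel}
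f(s_1)+\dots+f(s_j)=0.
\end{equation}
Every $g\in G$ has the form $st$ with $\bar s,\bar t\in U$; put $\phi(g)=f(s)+f(t)$. By \eqref{eq:rel} with $j=2$ we have $2f(s)=0$. The case $j=4$ then shows that $\phi$ is well defined, and the case $j=6$ shows that $\phi:G\to L$ is a homomorphism. It vanishes on squares, hence on $G^2$, and $\phi(s)=f(s)$ for $\bar s\in U$. Therefore
$$\sum_{\bar s}X(\bar s)f(s)=\phi\Big(\prod_{\bar s}s^{X(\bar s)}\Big)=0.$$
\end{proof}

We can now absorb all balanced subsets of $R$ with one set, whose size is linear in $|R|$.

\begin{Proposition}\label{prop:abs}
There is $C=C(k)\geq1$ such that the following holds for large $v$. Let $R$ be a spanning set and let $\Phi\supseteq R$ be a set of at most $v/C$ classes. Then there is a set $A$ of at most $C|R|$ classes, disjoint from $\Phi$, such that $A+X$ is decomposable for every balanced subset $X$ of $R$, including the empty one.
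\end{Proposition}

\begin{proof}
Implied constants in this proof depend only on $k$. Let $U=R\cup\{\bar1\}$.

\smallskip
STEP 1: Generators modulo $h$. The image in $\Z_h^U$ of the balanced vectors supported on $U$ is a group of order at most $h^{|U|}$. By Lemma \ref{lem:lattice} it is generated by null multisets of size at most $h$. Choose such generators one at a time, each outside the subgroup generated so far. The order at least doubles at each step, so at most $|U|\log_2h$ are needed. Listing each of them $h-1$ times, we obtain null multisets $Y_1,\dots,Y_\ell$ on $U$, with $|Y_i|\leq h$ and $\ell=O(|R|)$, such that for every balanced $X\subseteq R$ there is $I\subseteq\{1,\dots,\ell\}$ with
\begin{equation}\label{eq:mod}
X(\omega)+\sum_{i\in I}Y_i(\omega)\equiv0\pmod h\qquad\mbox{for all }\omega\in U.
\end{equation}

STEP 2: Words. The $Y_i$ may overlap heavily, so we replace their elements by disjoint substitutes. A {\em word} for a class $\omega$ is a set of $r\in\{1,m+1\}$ ordinary classes that can be written as $\bar t_1+\dots+\bar t_r$ with $t_1\cdots t_r\in\omega$. By reversing and inverting the $t_i$, either element of $\omega$ can be made the product. Since $r\equiv1\pmod m$, we have:
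\begin{itemize}
\item[$(*)$] if $\omega_1+\dots+\omega_n$ is null and $W_i$ is a word for $\omega_i$, then $W_1+\dots+W_n$ is null.
\end{itemize}
If $\omega\in R$, then $\{\omega\}$ is a word for $\omega$. For any $g\in G$, a word of size $m+1$ for $\bar g$ can be found that avoids any given $v/(4m+4)$ classes. To see this, apply Lemma \ref{lem:label} to a path with $m+1\geq4$ edges whose ends have labels $g$ and $1$.

For $\omega\in U$ put $a_\omega=R(\omega)+\sum_{i=1}^\ell Y_i(\omega)$. Form a sequence $\mathcal L_\omega$ consisting of the following words for $\omega$:
\begin{itemize}
\item $a_\omega$ {\em primary} words, namely $Y_i(\omega)$ new words {\em assigned to $i$} for each $i$, together with $\{\omega\}$ if $\omega\in R$;
\item $h\lceil a_\omega/h\rceil$ further new words, called {\em spare}.
\end{itemize}
Order $\mathcal L_\omega$ so that no two primary words are adjacent. All new words have size $m+1$, and each is chosen disjoint from $\Phi$ and from all new words chosen earlier. The sequences have total length $O(|R|)$. Let $A_0$ be the union of all new words.

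\smallskip
STEP 3: The set $A$. Let $\mathcal Y$ consist of
\begin{itemize}
\item for each $i$, the union $\widehat Y_i$ of the words assigned to $i$;
\item for each $\omega$, all unions of $h$ terms of $\mathcal L_\omega$ whose positions differ pairwise by less than $2h$.
\end{itemize}
Since $Y_i$ and $h\omega$ are null, $(*)$ shows that each member of $\mathcal Y$ is a null set of at most $h(m+1)$ ordinary classes. Each term of a sequence is the first term of at most $2^{2h}$ of the unions, so $|\mathcal Y|=O(|R|)$. For each $Y\in\mathcal Y$ in turn, take $A_Y$ from Proposition \ref{prop:small}, disjoint from $\Phi$, from $A_0$ and from the earlier sets $A_{Y'}$. Put
$$A=A_0+\sum_{Y\in\mathcal Y}A_Y.$$
Altogether Steps 2 and 3 choose at most $C_1|R|$ classes, and each choice is possible as long as at most $v/C_2$ classes must be avoided, where $C_1,C_2\geq 1$ depend only on $k$. So with $C=(C_1+1)C_2$ all choices can be made, and $|A|\leq C|R|$.

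\smallskip
STEP 4: Verification. Let $X\subseteq R$ be balanced and take $I$ as in \eqref{eq:mod}. From each $\mathcal L_\omega$ delete the words assigned to indices $i\notin I$, and delete $\{\omega\}$ if $\omega\in R\setminus X$. By \eqref{eq:mod}, the number of remaining terms is a multiple of $h$. Cut them into runs of $h$ successive terms. No two deleted terms were adjacent, so the union of each run belongs to $\mathcal Y$. These unions and the sets $\widehat Y_i$ with $i\notin I$ form a subfamily $\mathcal Y'\subseteq\mathcal Y$ that partitions $A_0+X$. Hence
$$A+X=\sum_{Y\in\mathcal Y'}(A_Y+Y)+\sum_{Y\in\mathcal Y\setminus\mathcal Y'}A_Y$$
is decomposable.
\end{proof}

\section{Existence of relative and strong difference families}

Two more ingredients are needed: a reserve that can complete any class to a block, and an approximate decomposition. For the reserve we bound the number of square roots of an element. Bounds of this kind are known (cf.\ \cite{mp}), and a weak one is enough.

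\begin{Lemma}\label{lem:roots}
An element $g\neq1$ has at most $6v/7$ square roots.
\end{Lemma}

\begin{proof}
Suppose otherwise. For independent uniform $x,y,z\in G$, each of $x,y,z,xy,xz,yz,xyz$ is uniform, so for some choice all seven have square $g$. The equation $(az)^2=z^2$ means that $z^{-1}az=a^{-1}$. Thus conjugation by $z$ inverts $x$, $y$ and $xy$, which forces $xy=yx$. Then $g=(xy)^2=x^2y^2=g^2$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:reserve}
For every $p\in(0,1)$ there is $\theta=\theta(k,p)\in(0,p)$ such that, for large $v$, some set $R_0$ of at most $2pv$ classes has the following property. For every $g\neq1$ and every set $\Phi$ of at most $\theta v$ classes, there is a block $B=[1,g,x_3,\dots,x_k]$ such that $\partial B-\bar g$ is a subset of $R_0\setminus\Phi$.
\end{Lemma}

\begin{proof}
Fix $g\neq1$. Call $(x_3,\dots,x_k)\in G^{k-2}$ {\em proper} if the $m-1$ classes in $\partial B-\bar g$ are distinct. For a uniformly random tuple, $x_j$ and $x_jg^{-1}$ have the same class exactly when $x_j^2=g$. These $k-2$ events are independent, and each has probability at most $6/7$ by Lemma \ref{lem:roots}. Any other two of the classes agree with probability at most $2/v$, as in Lemma \ref{lem:label}. So the tuple is proper with probability at least $7^{2-k}-m^2/v\geq 8^{2-k}$.

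Put each class in $R_0$ independently with probability $p$, and let $\rho=8^{2-k}p^{m-1}$. The number $n_g$ of proper tuples with $\partial B-\bar g\subseteq R_0$ has mean at least $\rho v^{k-2}$. A given class occurs in $\partial B-\bar g$ for at most $2mv^{k-3}$ tuples. The bounded differences inequality \cite{mcd} therefore gives
$$\Pr\big(n_g\leq\rho v^{k-2}/2\big)\leq\exp\big(-\rho^2v/(8m^2)\big).$$
Also $|R_0|\leq2pv$ with probability at least $1/2$, by Markov's inequality. So we can fix $R_0$ with $|R_0|\leq 2pv$ and $n_g>\rho v^{k-2}/2$ for all $g\neq1$. With $\theta=\rho/(4m)$, the set $\Phi$ excludes at most $2m\theta v^{k-2}=\rho v^{k-2}/2$ tuples, and one remains.
\end{proof}

The next lemma is related to the theorem of Chee \cite{chee}. The point here is that $D$ may be deficient on an arbitrary set of fixed positive density, while the uncovered part is as small as we please. The constant $\gamma$ is that of Theorem \ref{thm:dense}.

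\begin{Lemma}\label{lem:approx}
Let $\lambda\geq1$ be an integer, let $\zeta\in(0,1)$, and let $v$ be large. Suppose that $D$ satisfies {\rm (A1)}, that $D(1)=0$, that $D(g)\geq\lambda$ for all but at most $\gamma v/2$ elements $g$, and that $\sum_g\max\{D(g)-\lambda,0\}\leq\zeta v$. Then there is a decomposable $P\leq T_D$ with $|T_D-P|\leq2\zeta v$.
\end{Lemma}

\begin{proof}
Write $T=T_D$, so that $|T|=|D|/2\leq\lambda v$. For $1\leq j\leq\lambda$ let $S_j=\{g:D(g)\geq j\}$. These sets are closed under inversion, have size at least $(1-\gamma/2)v$, and satisfy $\sum_j|S_j|\geq|D|-\zeta v$.

Let $n\geq n_0$ be a large constant depending on $k,\lambda,\zeta$. Regard $x\in G^n$ as a labelling of $K_n$, and let $\Gamma_j(x)$ be the spanning subgraph formed by the edges $ab$ with $x_ax_b^{-1}\in S_j$. Call $x$ {\em good} if the edges of $K_n$ have distinct classes and every $\Gamma_j(x)$ has minimum degree at least $(1-\gamma)n$. For uniformly random $x$, each degree in $\Gamma_j(x)$ is binomial with parameters $n-1$ and $|S_j|/v$, and the differences along two distinct edges are independent and uniform. By Chernoff's bound, if $n$ is large and then $v$ is large, at most $(\zeta/\lambda)v^n$ labellings are not good.

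For every good $x$ and every $j$, fix a fractional $K_k$-decomposition of $\Gamma_j(x)$, using Theorem \ref{thm:dense}. Multiply its weights by
$$\kappa=\frac{1}{n(n-1)v^{n-1}},$$
and transfer the weight of each clique $K$ to the $m$-set of classes $\partial K$. Add up these weights over all good $x$ and all $j$. The resulting weighting has three properties.
\begin{itemize}
\item The sets containing $\bar g$ have total weight at most $\kappa D(g)\binom n2|\bar g|v^{n-1}=T(\bar g)$. Indeed, $g$ lies in at most $D(g)$ sets $S_j$, and a given edge has class $\bar g$ for $|\bar g|v^{n-1}$ labellings.
\item The sets containing two given distinct classes have total weight at most $4\kappa\lambda n^4v^{n-2}$, because both classes appear in at most $4n^4v^{n-2}$ labellings. This bound tends to $0$ as $v\to\infty$.
\item The sum $w$ of all weights satisfies
$$mw=\kappa\sum_j\sum_{x\ {\rm good}}|E(\Gamma_j(x))|\geq\frac12\sum_j\Big(|S_j|-\frac{\zeta v}{\lambda}\Big)\geq|T|-\zeta v.$$
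\end{itemize}
Take a vertex set consisting of $T(\omega)$ copies of each class $\omega$. Share the weight of each $m$-set of classes equally among the $m$-sets of copies lying over it. Theorem \ref{thm:kahn} applies with $\eta=\zeta/(m\lambda)$, and gives a matching that covers at least $mw-m\eta|T|\geq|T|-2\zeta v$ vertices. Each of its edges lies over a set $\partial K$, and the sum of these sets is the required $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C$ from Proposition \ref{prop:abs} and let $p=\gamma/(24C)$. Take $\theta$ and $R_0$ from Lemma \ref{lem:reserve}, and let $\varepsilon=\theta/(2m)$. All these constants depend only on $k$. Write $T=T_D$.

Let $\Phi_0$ be the set of classes $\bar g$ that are not ordinary or have $D(g)\neq\lambda$. For large $v$ we have $|\Phi_0|\leq2\varepsilon v$, and every class outside $\Phi_0$ occurs in $T$. Put $R=R_0\setminus\Phi_0$. Lemma \ref{lem:reserve} with $\Phi=\Phi_0$ shows that $R$ is spanning, since $g=(gx_3^{-1})x_3$. As $|R\cup\Phi_0|\leq4pv\leq v/C$, Proposition \ref{prop:abs} provides an absorbing set $A$ for $R$, disjoint from $R\cup\Phi_0$, with $|A|\leq2Cpv$.

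We have $R+A\leq T$, so $T-R-A=T_{D'}$ for some $D'\leq D$ satisfying (A1). Moreover $D'(g)=\lambda$ unless $\bar g\in\Phi_0\cup R\cup A$, and this excludes at most $2(4p+2Cp)v\leq\gamma v/2$ elements. Lemma \ref{lem:approx} with $\zeta=\varepsilon$ gives
$$T-R-A=P+Z,$$
where $P$ is decomposable and $Z$ is a multiset of at most $2\varepsilon v$ classes, none of them $\bar1$.

For each element $\bar g$ of $Z$ in turn, counted with multiplicity, use Lemma \ref{lem:reserve} to find a block $B$ such that $\partial B-\bar g$ consists of $m-1$ distinct classes of $R$ not used before. At most $|\Phi_0|+(m-1)|Z|\leq\theta v$ classes ever have to be avoided, so this is possible. We obtain $Z+R=P'+X$, where $P'$ is decomposable and $X\subseteq R$. Thus
$$T=P+P'+A+X.$$
Here $T$ is balanced by hypothesis, and $P$, $P'$ and $A$ are balanced because they are decomposable. So $X$ is balanced, $A+X$ is decomposable, and $T$ is decomposable. Since $D(1)=0$, the blocks have no repeated entries.
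\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DF}]
The three conditions say that $\underline\lambda(G\setminus N)$ is admissible, so they are necessary. For given $G$ and $N$, the values of $\lambda$ that satisfy them are the multiples of a single integer $\lambda_0$, and $\lambda_0$ divides $2h$. Since a family may be repeated, it suffices to treat $\lambda=\lambda_0\leq2h$. For $D=\underline\lambda(G\setminus N)$ we have
$$\sum_g|D(g)-\lambda|=\lambda|N|\leq\frac{2hv}{u_0}.$$
So Theorem \ref{thm:main} applies once $u_0\geq2h/\varepsilon$ and $u_0\geq v_0(k,\lambda)$ for all $\lambda\leq2h$.
\end{proof}

We now return to the setting of \cite{ccfw}.

\begin{Theorem}\label{thm:lift}
Suppose that a $(G,k,\mu)$-SDF exists. Then a $(G\times M,G\times\{1\},k,1)$-DF exists for every group $M$ whose order $q$ satisfies $q\equiv1\pmod\mu$ and $q\geq u_0(k)$.
\end{Theorem}

\begin{proof}
By Proposition \ref{prop:nec}, $\underline\mu G$ is admissible. In particular $\mu$ is even, so $q$ is odd and all involutions of $G\times M$ lie in $G\times\{1\}$. Next, $h$ divides $\mu|G|$ and hence $(q-1)|G|$. Finally, since $q$ is odd, a subgroup of index $2$ has the form $H_0\times M$. There are $(q-1)|G\setminus H_0|$ elements outside both it and $G\times\{1\}$. This number is a multiple of $\mu|G\setminus H_0|$, which is divisible by $4$ when $k$ is odd. Apply Theorem \ref{thm:DF}.
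\end{proof}

\begin{Remark}\label{rmk:compare}
Theorems $2$ and $4$ of {\rm \cite{ccfw}} give this conclusion for abelian $G$, for SDFs of special form, and for $M=\F_q$, with thresholds that tend to infinity with $\mu$. Our threshold is uniform in $\mu$, so for fixed $k$ it is the smaller one when $\mu$ is large. On the other hand we do not compute $u_0(k)$, and the explicit bounds and small examples of {\rm \cite{ccfw}} do not follow from our results.
\end{Remark}

The existence of the SDFs themselves can also be decided in large groups.

\begin{Theorem}\label{thm:SDF}
There is $v_1=v_1(k)$ such that, for every group $G$ of order $v\geq v_1$ and every $\mu\geq 1$, a $(G,k,\mu)$-SDF exists if and only if
\begin{itemize}
\item[$1)$] $\mu$ is even and $\mu v\equiv0\pmod{k(k-1)}$;
\item[$2)$] $\mu v\equiv0\pmod 8$ if $k$ is odd and $G$ has a subgroup of index $2$.
\end{itemize}
\end{Theorem}

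\begin{proof}
The conditions say that $\underline\mu G$ is admissible, so they are necessary. For sufficiency we may assume $\mu\leq2h$, as in the proof of Theorem \ref{thm:DF}. Let $T=T_{\underline\mu G}$ and $S=\{g:T(\bar g)\geq2\}$.

We claim that $|S|\geq v/4$. If $\mu\geq4$, then $S=G$. If $\mu=2$, then $G\setminus S=E:=\{g:g^2=1\}$. Suppose that $|E|>3v/4$. Each $a\in E$ commutes with the more than $v/2$ elements of $E\cap aE$, so it is central. Hence $G=\langle E\rangle$ is an elementary abelian $2$-group. This is impossible, because $k(k-1)$ divides $2v$ and has an odd prime factor.

Take a family $\mathfrak B_0$ of $\mu/2$ blocks $B=[1,1,x_3,\dots,x_k]$, all free entries being independent and uniform. For each of them,
$$\partial B=\bar1+2\sum_{i\geq3}\bar x_i+\sum_{3\leq i<j}\overline{x_ix_j^{-1}}.$$
With probability at least $4^{-(k-2)\mu/2}-O(1/v)>0$, all free entries lie in $S$, and the classes $\bar x_i$ and $\overline{x_ix_j^{-1}}$ of all these blocks are distinct and different from $\bar1$. Then $D=\underline\mu G-\Delta\mathfrak B_0$ is an admissible multiset with $D(1)=0$ and $\sum_g|D(g)-\mu|=\mu h/2$. Theorem \ref{thm:main} completes $\mathfrak B_0$ to an SDF.
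\end{proof}

\section{Applications}

\subsection{Strictly cyclic group divisible designs}

A {\em $k$-GDD of type $n^u$} consists of $nu$ points, a partition of them into $u$ parts of size $n$, and a family of $k$-subsets covering each pair from different parts once and no other pair. The right translates of the blocks of a $(G,N,k,1)$-DF form such a design, whose parts are the right cosets of $N$. A GDD is {\em strictly cyclic} if a cyclic group of automorphisms acts regularly on its points and every block has trivial stabilizer. Such a design of type $n^u$ is equivalent to a cyclic $(nu,n,k,1)$-DF (see \cite[Section 3.1]{zz}).

\begin{Theorem}\label{thm:cyclic}
Let $n\geq1$ and $u\geq u_0(k)$. A cyclic $(nu,n,k,1)$-DF, or equivalently a strictly cyclic $k$-GDD of type $n^u$, exists if and only if
\begin{itemize}
\item[$1)$] $n(u-1)\equiv0\pmod{k(k-1)}$;
\item[$2)$] $u\equiv0,1\pmod4$ if $k$ is odd and $n\equiv2\pmod4$.
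\end{itemize}
\end{Theorem}

\begin{proof}
We apply Theorem \ref{thm:DF} and may assume 1). If $n$ is odd, then so is $u$, and nothing else has to be checked. Let $n$ be even. Then $N$ contains the only involution. The number of odd residues outside $N$ is $nu/2$ for even $u$ and $n(u-1)/2$ for odd $u$. It fails to be a multiple of $4$ exactly when $n\equiv2\pmod4$ and $u\equiv2,3\pmod4$.
\end{proof}

For $k=3$ these are the conditions found in \cite{wc}.

\begin{Example}
The table compares Theorem $\ref{thm:cyclic}$ with some of the series in {\rm \cite[Theorems 3 and 5]{ccfw}}.
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
$(n,k)$ & primes $u$ treated in {\rm \cite{ccfw}} & exact condition on large integers $u$\\\hline
$(10,5)$ & $u\equiv1\pmod{12}$ & $u\equiv1\pmod4$\\\hline
$(12,5)$ & $u\equiv1\pmod{20}$ & $u\equiv1\pmod5$\\\hline
$(15,6)$, $(21,7)$ & $u\equiv1\pmod{12}$ & $u$ odd\\\hline
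$(30,6)$ & $u\equiv1\pmod6$ & none\\\hline
$(63,8)$, $(81,9)$ & $u\equiv1\pmod8$ & $u\equiv1\pmod8$\\\hline
\end{tabular}
\end{center}
\end{Example}

\subsection{Cyclic and $1$-rotational balanced incomplete block designs}

A $(v,k,1)$-BIBD is a $k$-GDD of type $1^v$. It is {\em cyclic} if some automorphism is a $v$-cycle, and {\em $1$-rotational} if some automorphism is a $(v-1)$-cycle.

\begin{Theorem}\label{thm:BIBD}
Let $v$ be large in terms of $k$.
\begin{itemize}
\item[$(1)$] If $v\equiv1\pmod{k(k-1)}$, then every group of order $v$ is a point-regular automorphism group of some $(v,k,1)$-BIBD.
\item[$(2)$] A cyclic $(v,k,1)$-BIBD exists if and only if $v\equiv1,k\pmod{k(k-1)}$.
\item[$(3)$] A $1$-rotational $(v,k,1)$-BIBD exists if and only if $v\equiv k\pmod{k(k-1)}$ and, when $k\equiv3\pmod4$, also $(v-1)/(k-1)\equiv0,1\pmod4$.
\end{itemize}
\end{Theorem}

\begin{proof}
In (1) the order is odd, so Theorem \ref{thm:DF} applies with $N=\{1\}$.

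For (2) and (3) we recall a standard fact. Suppose that a BIBD is invariant under the translations of $\Z_n$, and that a block $B\subseteq\Z_n$ is fixed by some $s\neq0$. For $x,y\in B$, both $B$ and $B+y-x$ contain $y$ and $y+s$, so they coincide. Hence $B$ is a coset of the subgroup of order $k$.

A cyclic BIBD thus has at most one short orbit of blocks, and counting differences gives $v\equiv1,k\pmod h$. Conversely, Theorem \ref{thm:cyclic} with $n=1$ or $n=k$ gives a cyclic DF, since its condition 2) is then vacuous. Develop it, and add the cosets of the subgroup when $n=k$.

In a $1$-rotational BIBD on $\Z_{v-1}\cup\{\infty\}$, the blocks through $\infty$ induce a translation-invariant partition of $\Z_{v-1}$. Its parts are therefore the cosets of the subgroup of order $k-1$. Another short orbit would give both $k\mid v-1$ and $v-2\equiv(k-2)+(k-1)\pmod h$, whence $k\mid2$, which is false. So the design is equivalent to a cyclic $(v-1,k-1,k,1)$-DF, and Theorem \ref{thm:cyclic} gives (3).
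\end{proof}

\subsection{Optical orthogonal codes}

A $(v,k,1)$ {\em optical orthogonal code} (OOC) is a family $\mathfrak B$ of $k$-subsets of $\Z_v$ for which $\Delta\mathfrak B$ is a set. Its size is at most the Johnson bound $J=\lfloor(v-1)/(k(k-1))\rfloor$, and it is {\em optimal} if it attains this bound. Chee \cite{chee} proved that the maximum size is $(1-o(1))J$ for fixed $k$. We find its exact value.

\begin{Theorem}\label{thm:OOC}
Let $v$ be large in terms of $k$. The maximum size of a $(v,k,1)$-OOC is $J-1$ if
$$k\mbox{ is odd},\qquad v\equiv2\pmod{k(k-1)}\qquad\mbox{and}\qquad v\equiv4,6\pmod8,$$
and it is $J$ in all other cases.
\end{Theorem}

\begin{proof}
There are $w=\lfloor(v-1)/2\rfloor$ two-element classes in $\Z_v$, and $J=\lfloor w/m\rfloor$. Let $t\in\{J-1,J\}$. By Proposition \ref{prop:nec} and Theorem \ref{thm:main}, an OOC of size $t$ exists if and only if some $mt$ of these classes form a balanced set. If $k$ is even or $v$ is odd, any choice will do.

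Let $k$ be odd and $v$ even. We need an even number of the chosen classes to consist of odd residues. If $mt<w$, this can be arranged by exchanging, if necessary, a chosen class for an unchosen one of the other parity. The only remaining case is $t=J$ and $mJ=w$, that is, $v\equiv2\pmod h$. Then all $w$ classes must be chosen, and $\lfloor v/4\rfloor$ of them are odd. This number is odd exactly when $v\equiv4,6\pmod8$.
\end{proof}

For instance, optimal $(81q,9,1)$-OOCs exist for all large $q$. The construction in \cite[Section 4.3]{ccfw} could not supply these, for lack of a suitable code of length $81$.

\section{Concluding remarks}

Some lower bound on $|G:N|$ is needed in Theorem \ref{thm:DF}, because the entries of a block lie in distinct cosets of $N$. The same observation, applied to subgroups of index $k-1$, shows that the tolerance $\varepsilon v$ in Theorem \ref{thm:main} is best possible up to the value of $\varepsilon$. Any value of $u_0(k)$ extracted from our proof would be far beyond computer search. It would be valuable to find a bound small enough to finish the cases $k=5$ and $k=6$, perhaps with the help of the cyclotomic constructions of \cite{bp,ccfw}.

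Our blocks contribute their full lists of differences. In non-abelian groups, point-regular designs can also have short orbits that do not consist of cosets; Lu \cite{lu} studies these for $k=6$. Theorem \ref{thm:main} allows the omitted differences to form an arbitrary small set, so it may help to decide which large groups act regularly on a BIBD with such orbits.

Finally, the approximate theorem of \cite{chee} also covers optical orthogonal codes with correlation greater than $1$. Our argument deals only with pairs, and we leave the exact problem for those codes open.

\end{document}
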